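\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E\,}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{Gradient Flow at the Capacity of the Perceptron:\\
Critical Exponents and Average-case Relaxation Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gradient descent on a random system of linear inequalities slows down as the
system approaches its satisfiability, or jamming, threshold. The threshold has
been known for decades, but the slowdown has been studied mainly through
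simulations and scaling arguments. We determine its exponents for gradient flow
on the Gaussian spherical perceptron, from a random start, along the whole
convex part of the jamming line. At Cover's capacity of two constraints per
variable the energy decays like $t^{-3/2}$. With $\alpha<2$ constraints per
variable and zero margin, the relaxation time is of order $(2-\alpha)^{-4/3}$.
At a threshold with positive margin the energy is asymptotic to an explicit
multiple of $t^{-2}$, and the relaxation exponent is $1$. All exponents come
with matching upper and lower bounds.
\end{abstract}

\section{Introduction}
The perceptron asks for a unit vector that satisfies $M$ random linear
inequalities in dimension $N$. Its capacity was found by Cover \cite{cover} and
Gardner \cite{gardner}, and the model has since become the standard mean-field
description of jamming \cite{franz}. Simulations show that the time gradient
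descent needs to find a solution diverges at the capacity \cite{hwang}.

Computing this divergence has remained an open problem. Dynamical mean-field
theory describes the flow on bounded time intervals, but its equations have not
been solved at long critical times. The bulk spectrum of the Hessian does not
give the answer either. The slowest mode is an isolated eigenvalue, created by
the way the dynamics selects its active constraints \cite{hwang,manacorda}.

We solve the problem at every threshold with nonnegative margin. There are two
classes of behavior (Table~\ref{tab}). They differ in whether the number of
tight constraints at the threshold is smaller than the dimension
(\emph{hypostatic}) or equal to it (\emph{isostatic}).

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
\textbf{Threshold} & \textbf{Energy at the threshold} &
\textbf{Relaxation time at distance $\delta$}\\
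\midrule
Isostatic ($\alpha=2$) & $\asymp t^{-3/2}$ & $\asymp\delta^{-4/3}$\\
Hypostatic ($\alpha<2$) & $\sim t^{-2}/(8(1-z)^2)$ & $\asymp\delta^{-1}$\\
\bottomrule
\end{tabular}
\caption{\textbf{Critical behavior of gradient flow} from a random start. Here
$z$ is the number of tight constraints per variable, given in \eqref{eq:kc}.}
\label{tab}
\end{table}

\paragraph{Notation.}
We write $u_\pm=\max(\pm u,0)$, coordinatewise for vectors, and identify a
scalar $\kappa$ with $\kappa\one$. The standard normal distribution function is
$\Phi$. The abbreviation w.h.p.\ means with probability tending to one as
$N\to\infty$, all other parameters being fixed. Positive constants $c,C$ may
change from line to line. Unless stated otherwise, they are absolute when
$\alpha\in[1,2]$ and may depend on $\alpha$ when $\alpha<1$. We write $a\asymp b$
for $cb\le a\le Cb$.

\subsection{Main results}
Let $A\in\R^{M\times N}$ have i.i.d.\ standard Gaussian entries, with
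$M/N\to\alpha\in(0,2]$. For a margin $\kappa$, we seek a unit vector with
$Ax\ge\kappa$ by running gradient flow on the sphere:
\begin{equation}\label{eq:flow}
H(x)=\frac1{2N}\sum_{i=1}^M\bigl(\kappa-(Ax)_i\bigr)_+^2,\qquad
\dot x_t=-(\mathrm{Id}-x_tx_t^T)\nabla H(x_t).
\end{equation}
The start $x_0$ is uniform on the sphere and independent of $A$. This is the
dynamics of \cite{hwang}, with the same unit of time. For $Z\sim N(0,1)$, define
the critical margin $\kappa_c\ge0$ and the contact number $z$ by
\begin{equation}\label{eq:kc}
\alpha\,\E(\kappa_c-Z)_+^2=1,\qquad z=\alpha\Phi(\kappa_c).
\end{equation}
Gaussian integration by parts gives $1-z=\kappa_c\,\alpha\,\E(\kappa_c-Z)_+$.
So $z<1$ if $\alpha<2$, while $\kappa_c=0$ and $z=1$ if $\alpha=2$. For
$\alpha\in[1,2]$ we have $\kappa_c\asymp1-z\asymp2-\alpha$.

\begin{theorem}[Decay at the threshold]\label{thm:crit}
Let $\kappa=\kappa_c$. Then $H(x_t)$ converges in probability, locally uniformly
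in $t$, to a deterministic function $e(t)$.
\begin{enumerate}
\item[(a)] If $\alpha=2$, then $e(t)\asymp t^{-3/2}$ for all $t\ge1$. If
$\alpha\in[1,2)$, the same holds for $1\le t\le c(2-\alpha)^{-4}$.
\item[(b)] If $\alpha<2$, then $t^2e(t)\to\dfrac1{8(1-z)^2}$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

Below the threshold we control the flow for all time at finite $N$. The
\emph{relaxation time} is
\[
\tau=\lim_{t\to\infty}\frac{t}{\log(1/H(x_t))},
\]
where $t\to\infty$ is taken before $N\to\infty$.

\begin{theorem}[Relaxation below the threshold]\label{thm:relax}
Let $\kappa=\kappa_c-\delta$ with $\delta>0$, and consider either regime:
\begin{enumerate}
\item[(a)] $\alpha\in[1,2]$, $C(2-\alpha)^3\le\delta\le c$, and $\beta=4/3$, with
absolute constants;
\item[(b)] $\alpha<2$, $\delta\le c$, and $\beta=1$, with constants depending on
$\alpha$.
\end{enumerate}
Then w.h.p., simultaneously for all $t\ge1$,
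\begin{equation}\label{eq:main}
c\,t^{-2/\beta}e^{-C\delta^\beta t}\le H(x_t)\le
C\,t^{-2/\beta}e^{-c\delta^\beta t}.
\end{equation}
Moreover, w.h.p.\ the limit $\tau$ exists and $\tau\asymp\delta^{-\beta}$.
\end{theorem}

The classical problem of linear separation is the case $\kappa=0$. There
$\delta=\kappa_c\asymp2-\alpha$, so regime (a) applies near $\alpha=2$.

\begin{corollary}[Linear separation near capacity]\label{cor}
Let $\kappa=0$ and $2-c\le\alpha<2$. W.h.p., $\tau\asymp(2-\alpha)^{-4/3}$, and
for all $0<\varepsilon\le c$ the halting time satisfies
\[
\inf\{t:H(x_t)\le\varepsilon\}\asymp(2-\alpha)^{-4/3}
\log\Bigl(1+(2-\alpha)^{4/3}\varepsilon^{-2/3}\Bigr).
\]
\end{corollary}

\subsection{Comparison with quadratic problems}
For a nearly square system of Gaussian \emph{equations}, the relaxation time
diverges with exponent $2$, as dictated by the edge of the Mar\v cenko--Pastur
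law. The exponent $4/3$ for inequalities has a different origin. At an isostatic
threshold, moving a distance $r$ from the solution costs energy at least of
order $r^6$. This gives the upper bound $t^{-3/2}$. The energy then reaches the
scale $\delta^2$, at which a change $\delta$ in the margin is felt, at time
$\delta^{-4/3}$.

The main work is to show that a random start cannot converge faster. The flow
builds its correlation with the data by accumulating forces. An exact sum rule
weights each past force by the normalized trace of the linearized flow. We show
that this trace is of order at most $t^{-1/4}$ when the flow is slow, so the
accumulated force must be of order at least $t^{1/4}$. A separate sensitivity
argument excludes a flow that is never slow.

We do not treat thresholds with $\alpha>2$. There the critical margin is
negative, the landscape is nonconvex, and other exponents are expected.

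\paragraph{Related work.}
The capacity formula \eqref{eq:kc} is proved in \cite{shcherbina,stojnic}. The
static theory of jamming in the perceptron is developed in \cite{franz}, and
limiting gap and force laws at margin $-1$ were recently obtained in
\cite{openai}. These works do not address the dynamics.

The closest work is that of Hwang and Ikeda \cite{hwang}. They simulated
\eqref{eq:flow}, found the isolated eigenvalue, and identified it with the
normalized unbalanced force, which we call $\Gamma$. Scaling arguments relating
it to missing contacts appear in \cite{lerner,hwang,ikedanote}; see
\cite{folena} for a review. Ikeda \cite{ikeda} found the exponent $1$ in a
different, solvable convex model, and noted that the relaxation time of the
perceptron had not been calculated. The mean-field equations were derived in
\cite{agoritsas}, and such equations are justified on bounded time intervals for
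smooth losses in \cite{celentano}. Manacorda and Zamponi \cite{manacorda}
analyzed their long-time limit below jamming and observed that the calculation
misses the isolated eigenvalue. To our knowledge, the results above are the
first rigorous determination of these dynamical exponents, and the value $4/3$
has not been predicted before.

Our proofs use the Gaussian conditioning technique of
\cite{bolthausen,bayati}. Obtaining average-case rates from normalized traces
and the Mar\v cenko--Pastur law is the method of \cite{paquette} for quadratic
objectives. Lemma~\ref{lem:trace} is a version for a Hessian that changes with
time, proved by Nash's argument \cite{nash}. Playing the stability of an
algorithm against the chaos of its target is an idea from spin glass theory
\cite{chatterjee,gamarnik}.

\medskip
Section~\ref{sec:setting} constructs the large-$N$ limit, and
Section~\ref{sec:rigid} proves the upper bounds. Sections~\ref{sec:hypo} and
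\ref{sec:iso} prove parts (b) and (a) of Theorem~\ref{thm:crit}.
Section~\ref{sec:relax} proves Theorem~\ref{thm:relax}.

\section{Problem setting}\label{sec:setting}
We give $\R^N$ the Euclidean inner product and $\R^M$ the inner product
$\ip uv=u^Tv/N$. The adjoint of $A$ is then $A^*=A^T/N$. We have $\|\one\|\le2$
for large $N$, and $\|A\|\le3$ w.h.p.\ \cite{davidson}. Define the forces, their
size, and the Lagrange multiplier by
\[
f_t=(\kappa-Ax_t)_+,\qquad p_t=\|f_t\|,\qquad
\mu_t=\ip{f_t}{Ax_t}=\kappa\ip\one{f_t}-p_t^2 .
\]
Then $H(x_t)=p_t^2/2$ and $\dot x_t=A^*f_t-\mu_tx_t$. We also set
\[
v_t=\|\dot x_t\|,\qquad \Gamma_t=v_t^2/p_t^2,\qquad P_t=\int_0^tp_s\,ds .
\]

\begin{lemma}[Monotonicity]\label{lem:mono}
If $p_0>0$, then $p_t>0$ and $\Gamma_t\le\|A\|^2$ for all $t$. For almost every
$t$,
\begin{equation}\label{eq:mono}
\dot p=-\Gamma p,\qquad \tfrac{d}{dt}v^2=-2\|\dot f\|^2-2\mu v^2,\qquad
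\dot\Gamma\le-2\mu\Gamma .
\end{equation}
\end{lemma}
\begin{proof}
Almost everywhere, $\dot f=-DA\dot x$, where $D$ is the diagonal indicator of
$\{f>0\}$. Since $\dot x\perp x$, we get $\ip f{\dot f}=-v^2$ and
$\ip{\ddot x}{\dot x}=-\|\dot f\|^2-\mu v^2$. These are the two identities. The
first also gives $v^2\le p\|\dot f\|$, so
$\dot\Gamma/2=-\|\dot f\|^2/p^2+v^4/p^4-\mu\Gamma\le-\mu\Gamma$. Finally,
$v\le\|A^*f\|\le\|A\|p$, which keeps $p$ positive.
\end{proof}

\subsection{The large-$N$ limit}
Let $A'$ be an independent copy of $A$. An \emph{expression} is a vector built
from $x_0$ and $\one$ by finitely many linear combinations, positive parts in
$\R^M$, and multiplications by $A,A'$ and their adjoints.

\begin{proposition}[Limit spaces]\label{prop:limit}
There are a Hilbert space $X$ containing a unit vector $x_0$, a closed space $F$
of square integrable random variables with inner product
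$\ip uv=\alpha\E uv$, and linear maps $I,I':X\to F$ and $J,J':F\to X$ with the
following properties.
\begin{enumerate}
\item[(i)] The space $F$ contains the constants and is closed under positive
parts. The variables $Ix$, $I'x$ are jointly centered Gaussian, with
$\E[Ix\,Iy]=\E[I'x\,I'y]=\ip xy$ and $\E[Ix\,I'y]=0$.
\item[(ii)] The maps $J,J'$ are isometries. Their ranges are orthogonal to each
other and to $x_0$.
\item[(iii)] Evaluate expressions in $X$ and $F$ by replacing $A,A'$ with
\[
\cA=I+J^*,\qquad \cA'=I'+J'^* .
\]
Inner products of expressions converge in probability to the corresponding inner
products. The joint empirical law of the coordinates of finitely many
expressions in $\R^M$ converges weakly in probability to the corresponding joint
law.
\end{enumerate}
\end{proposition}
\begin{proof}
List the expressions with rational coefficients, each after its subexpressions,
and construct their limits by induction. Real coefficients follow by
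approximation. Linear combinations and positive parts preserve (iii). We treat
products with $A$; those with $A'$ are handled in the same way with independent
randomness.

Suppose $A$ has been applied to $e_1,\dots,e_j$ and $A^*$ to
$\varphi_1,\dots,\varphi_k$. By Gram--Schmidt with the limiting coefficients, we
may take both families orthonormal in the limit. A vector with zero limiting
residual need not be multiplied, since its image is a combination of earlier
images up to an error $o_P(1)$ in norm. Given the past, the block of $A$ between
the orthogonal complements of the two families is a fresh Gaussian matrix. So the
next product has one of the forms
\begin{align*}
Ae_{j+1}&=\gamma_{j+1}+\textstyle\sum_{i\le k}\ip{A^*\varphi_i}{e_{j+1}}\varphi_i+o_P(1),\\
A^*\varphi_{k+1}&=\xi_{k+1}+\textstyle\sum_{i\le j}\ip{Ae_i}{\varphi_{k+1}}e_i+o_P(1),
\end{align*}
where $\gamma_{j+1}\sim N(0,\mathrm{Id}_M)$ and
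$\xi_{k+1}\sim N(0,\mathrm{Id}_N/N)$ are independent of the past. By the law of
large numbers, $\gamma_{j+1}$ becomes a new independent standard Gaussian
variable, and $\xi_{k+1}$ becomes a unit vector orthogonal to all earlier
vectors. This continues the induction.

Let $X$ and $F$ be the closed spans of the limits. Every expression is eventually
multiplied, so $(e_j)$ and $(\varphi_k)$ are orthonormal bases. Put
$Ie_j=\gamma_j$ and $J\varphi_k=\xi_k$. If $\varphi_i$ was multiplied before
$e_j$, the second formula shows that $\ip{A^*\varphi_i}{e_j}\to\ip{\xi_i}{e_j}$.
Otherwise $\ip{\xi_i}{e_j}=0$. Hence the limit of $Ae_j$ is $Ie_j+J^*e_j$. The
same argument identifies the limit of $A^*$ as $J+I^*$.
\end{proof}

Note that $\|\cA\|\le3$. Define the \emph{limit flow} in $X$ by the same
equations, with $\cA$ in place of $A$. When $\|A\|\le3$, the vector field is
bounded and Lipschitz near the unit sphere, uniformly in $N$. The Euler scheme
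therefore approximates both flows uniformly on bounded time intervals. Its
iterates are expressions once the scalars $\mu$ are replaced by their limits.

It follows that (iii) extends to $x_t$, $\dot x_t$, $Ax_t$ and $f_t$. The scalars
$p_t,\mu_t,v_t,\Gamma_t$ converge in probability, locally uniformly in $t$ by
equicontinuity. This proves the first assertion of Theorem~\ref{thm:crit}. The
limit flow inherits $\dot p=-\Gamma p$, the bound $\Gamma\le9$, and the
monotonicity of $\Gamma_t\exp(2\int_0^t\mu)$.

\emph{In Sections~\ref{sec:rigid}--\ref{sec:iso} we take $\kappa=\kappa_c$, and
all quantities refer to the limit unless we say that $N$ is finite.} By
\eqref{eq:kc}, $\|(\kappa-Ix)_+\|=1$ for every unit vector $x$. Since
$J^*x_0=0$, we have $p_0=1$.

\section{Near-solutions are rigid}\label{sec:rigid}
The exponent at the isostatic threshold comes from the following computation.

\begin{lemma}\label{lem:cubic}
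Let $Z,Y$ be jointly Gaussian and standard, with correlation $\cos\theta$ for some
$\theta\in[0,\pi]$. Then
\[
\E\min\{(Z-\kappa)_+,(\kappa-Y)_+\}^2\ge c\theta^3,\qquad
\E Z_+Y_-\asymp\theta^3 .
\]
\end{lemma}
\begin{proof}
Write $Z=aS+bW$ and $Y=aS-bW$, where $a=\cos(\theta/2)$, $b=\sin(\theta/2)$, and
$S,W$ are independent standard Gaussians. The minimum equals
$(bW-|aS-\kappa|)_+$. If $\theta\le\pi/2$, it is at least $b$ on the event
$\{W\ge2,\ |aS-\kappa|\le b\}$, which has probability at least $c\theta$. If
$\theta>\pi/2$, it is at least $1$ on $\{W\ge2\kappa+4,\ |S|\le1\}$. The same
bound with $\kappa=0$ gives $\E Z_+Y_-\ge c\theta^3$. For the upper bound, use
$Z_+Y_-\le b^2W^2\,1_{\{a|S|\le b|W|\}}$.
\end{proof}

We will also use the elementary identity
\begin{equation}\label{eq:kernel}
2\,\E Z_-Y_-=\cos\theta+2\,\E Z_+Y_- .
\end{equation}

\begin{lemma}[The critical solution]\label{lem:star}
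There is a unit vector $x^\star\perp x_0$ such that, with $Z^\star=Ix^\star$ and
$f^\star=(\kappa-Z^\star)_+$,
\[
Jf^\star=x^\star,\qquad \cA x^\star=\max(Z^\star,\kappa),\qquad
\cA^*f^\star=(1-z)x^\star,\qquad \kappa\ip\one{f^\star}=1-z .
\]
\end{lemma}
\begin{proof}
The map $\mathcal Tx=J(\kappa-Ix)_+$ sends the unit sphere of $X$ to itself. The
Hermite expansion gives
$\E(\psi(Z)-\psi(Y))^2\le2(1-\cos\theta)\,\E\psi'(Z)^2$ for Lipschitz $\psi$.
Hence $\|\mathcal Tx-\mathcal Ty\|^2\le z\|x-y\|^2$, and $\mathcal T$ is a
contraction if $\alpha<2$. If $\alpha=2$, then \eqref{eq:kernel} and
Lemma~\ref{lem:cubic} give
\[
\|\mathcal Tx-\mathcal Ty\|^2\le\|x-y\|^2-c\|x-y\|^3 .
\]
A self-map of a complete metric space that shrinks each distance $r>0$ to at most
$\omega(r)<r$, with $\omega$ continuous, has a fixed point \cite{boydwong}. So in
both cases there is a fixed point $x^\star=Jf^\star$. It is orthogonal to $x_0$,
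and $J^*x^\star=f^\star$ gives the formula for $\cA x^\star$. Gaussian
integration by parts gives $\ip{f^\star}{Iy}=-z\ip{x^\star}y$, that is,
$I^*f^\star=-zx^\star$. The last identity was noted after \eqref{eq:kc}.
\end{proof}

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $x\in X$ be a unit vector, and let $f,p,\mu,\Gamma$ be the associated
quantities.
\begin{enumerate}
\item[(a)] We have $\|x-x^\star\|^3\le Cp$ and $(1-z)\|x-x^\star\|^2\le2p$.
\item[(b)] If $p>0$, there is a standard Gaussian variable $Y$ with
\[
\|f/p-(\kappa-Y)_+\|^2\le C\bigl(p^{1/3}+\Gamma^{1/4}\bigr)^3 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Put $Z=Ix$ and $h=(\cA x-\kappa)_+$. Then $h-(Z-\kappa)=J^*x+f$ has norm at most
$1+p$. Its squared norm equals
$\|h-(Z-\kappa)_+\|^2+2\ip h{(\kappa-Z)_+}+1$. Since $p\le C$, we obtain
\begin{equation}\label{eq:primal}
\|h-(Z-\kappa)_+\|^2\le2p+p^2\le Cp .
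\end{equation}
Next let $\varphi\ge0$ be a unit vector of $F$, and put $y=J\varphi$ and $Y=Iy$.
Then
\begin{equation}\label{eq:dual}
\mathcal D(\varphi):=\ip{\cA^*\varphi}y-\kappa\ip\one\varphi
=1-\ip\varphi{\kappa-Y}\ge\tfrac12\|\varphi-(\kappa-Y)_+\|^2 .
\end{equation}
The minimum is Lipschitz in its arguments, and
$\min(h,\varphi)^2\le h\varphi$. Thus Lemma~\ref{lem:cubic}, \eqref{eq:primal}
and \eqref{eq:dual} yield
\begin{equation}\label{eq:both}
\|x-y\|^3\le C\bigl(\ip\varphi h+p+\mathcal D(\varphi)\bigr).
\end{equation}

For (a), take $\varphi=f^\star$. Then $y=x^\star$ and $\mathcal D(f^\star)=0$. By
Lemma~\ref{lem:star},
\[
0\le\ip{f^\star}h=\ip{f^\star}f+\ip{f^\star}{\cA x-\kappa}
\le p-\tfrac12(1-z)\|x-x^\star\|^2 .
\]
This is the second claim, and with \eqref{eq:both} it gives the first.

For (b), take $\varphi=f/p$, so that $\ip\varphi h=0$. We have
$\cA^*\varphi=(\mu/p)x+\xi$ with $\xi\perp x$ and $\|\xi\|=\sqrt\Gamma$. Also
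$\kappa\ip\one\varphi=\mu/p+p\ge0$. Therefore
\[
\mathcal D(\varphi)=-\frac\mu p\bigl(1-\ip xy\bigr)+\ip\xi{y-x}-p
\le p+\sqrt\Gamma\,\|x-y\| .
\]
Now \eqref{eq:both} gives $\|x-y\|\le C(p^{1/3}+\Gamma^{1/4})$, and
\eqref{eq:dual} finishes the proof.
\end{proof}

\begin{proposition}[Upper bounds]\label{prop:upper}
For all $t>0$ we have $p_t\le Ct^{-3/4}$ and $\|x_t-x^\star\|\le Ct^{-1/4}$. If
$\alpha<2$, then also $p_t\le C_\alpha t^{-1}$ and
$\|x_t-x^\star\|\le C_\alpha t^{-1/2}$, with $C_\alpha$ depending on $\alpha$.
\end{proposition}
\begin{proof}
Let $q_t=\ip{x_t}{x^\star}$ and $g=(Z^\star-\kappa)_+$. Then $q_0=0$ and
\[
\dot q=\ip f{\cA x^\star}-\mu q=\ip fg+\kappa\ip\one f(1-q)+p^2q .
\]
So $q$ is nonnegative and nondecreasing. The variables $f_0=(\kappa-Ix_0)_+$ and
$g$ are independent, which gives $\dot q_0\ge c$. Since $\dot q$ is Lipschitz,
$q_t\ge c$ for $t\ge1$. Hence $r_t^2=\|x_t-x^\star\|^2=2(1-q_t)$ satisfies
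$\frac d{dt}r^2\le-cp^2$ for $t\ge1$.

By Proposition~\ref{prop:rigid}(a), $\frac d{dt}r^2\le-cr^6$, so
$r_t\le Ct^{-1/4}$. If $\alpha<2$, then also $\frac d{dt}r^2\le-c(1-z)^2r^4$, so
$r_t\le C_\alpha t^{-1/2}$. As $p$ is decreasing, $tp_{2t}^2\le Cr_t^2$, which
gives the bounds on $p$. For $t\le2$ the claims follow from $p\le1$ and $r\le2$.
\end{proof}

In particular,
\begin{equation}\label{eq:integrals}
P_t\le Ct^{1/4},\qquad \int_0^\infty p_t^2\,dt\le C .
\end{equation}
Since $\mu\ge-p^2$, it follows that $\Gamma_t\le C\Gamma_s$ whenever $t\ge s$.

\section{Hypostatic thresholds have flat directions}\label{sec:hypo}
When $z<1$, a positive fraction of all directions is orthogonal to every
constraint that is active at late times. A random start keeps a component in
these directions, and that component can only shrink at rate $\mu$. Constants in
this section depend on $\alpha<2$.

\begin{proof}[Proof of Theorem~\ref{thm:crit}(b)]
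Put $m_t=\int_0^t\mu$. Choose $\eta>0$ and $z_1<1$ with
$\alpha\Phi(\kappa+2\eta)<z_1$. Proposition~\ref{prop:upper} gives
$\int_t^{2t}v\le(tp_t^2/2)^{1/2}\le Ct^{-1/2}$, so $\int_T^\infty v\to0$ as
$T\to\infty$. Also $\cA x_T\to\max(Z^\star,\kappa)$. We can therefore fix $T$ with
\[
\alpha\Pr(\cA x_T\le\kappa+2\eta)+\Bigl(\frac3\eta\int_T^\infty v\Bigr)^2<z_1 .
\]

\emph{Step 1: a conserved component.}
Fix $t>T$ and let $N$ be finite. Let $B$ be the set of indices $i$ with
$(Ax_s)_i\le\kappa+\eta$ for some $s\in[T,t]$. Such an index has
$(Ax_T)_i\le\kappa+2\eta$ or $\int_T^t|(A\dot x)_i|\ge\eta$. By the inequalities
of Minkowski and Chebyshev, $|B|\le z_1N$ w.h.p. Let $\Pi$ be the projection onto
the orthogonal complement of the rows indexed by $B$. On $[T,t]$ we have
$\Pi\dot x=-\mu\Pi x$, so
\begin{equation}\label{eq:flat}
\|\Pi x_t\|=e^{m_T-m_t}\|\Pi x_T\|,\qquad v_t\ge|\mu_t|\,\|\Pi x_t\| .
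\end{equation}

Condition on $A$ with $\|A\|\le3$. The map $x_0\mapsto x_T$ is a bi-Lipschitz
homeomorphism of the sphere with constant $e^{CT}$. So $x_T$ has density at most
$e^{CTN}$ with respect to the uniform law. For a fixed projection of rank at
least $(1-z_1)N$, the set of unit vectors whose projection has norm at most $a$
has uniform measure at most $(Ca)^{(1-z_1)N}$. A union bound over the $2^M$
possible sets $B$ shows that $\|\Pi x_T\|\ge a$ w.h.p., for some $a>0$ that
depends on $T$ but not on $t$.

\emph{Step 2: $m_t\to\infty$.}
For any $\varphi\in\R^M$, the vector $\Pi A^*\varphi$ depends only on the
coordinates of $\varphi$ outside $B$, where $Ax_t>\kappa+\eta$. Take for
$\varphi$ expressions that approximate $f^\star/(1-z)$, and use
$\cA^*f^\star=(1-z)x^\star$. Letting $N\to\infty$ in \eqref{eq:flat}, we get
\[
ae^{m_T-m_t}\le\|x_t-x^\star\|
+\frac3{1-z}\bigl\|f^\star1_{\{\cA x_t\ge\kappa+\eta\}}\bigr\| .
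\]
The right side tends to zero, because $\cA x_t\to\cA x^\star$ and
$\cA x^\star=\kappa$ on $\{f^\star>0\}$. Hence $m_t\to\infty$.

\emph{Step 3: asymptotics.}
Since $\Gamma_te^{2m_t}$ is nonincreasing, it has a limit $L\ge0$, and
$\Gamma_t\to0$. Proposition~\ref{prop:rigid}(b) now gives
\[
\mu_t/p_t=\kappa\ip\one{f_t/p_t}-p_t\longrightarrow1-z .
\]
By \eqref{eq:flat}, $\Gamma_t\ge(\mu_t/p_t)^2a^2e^{2m_T-2m_t}$, so $L>0$.
Therefore
\[
p_t=\int_t^\infty\Gamma_sp_s\,ds
\sim\frac L{1-z}\int_t^\infty e^{-2m_s}\mu_s\,ds
=\frac{Le^{-2m_t}}{2(1-z)}\sim\frac{\Gamma_t}{2(1-z)} .
\]
Thus $\frac d{dt}(1/p)=\Gamma/p\to2(1-z)$. This gives $p_t\sim1/(2(1-z)t)$, and
$e(t)=p_t^2/2$.
\end{proof}

\section{Isostatic thresholds obey a sum rule}\label{sec:iso}
The argument of Section~\ref{sec:hypo} degenerates as $z\to1$. We replace it with
one that is uniform in $\alpha\in[1,2]$.

\subsection{The trace of the linearized flow}
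Let $N$ be finite. Given a measurable family of diagonal matrices
$0\preceq D_t\preceq\mathrm{Id}$, define the propagator $U(t,s)$ by
\[
\partial_tU(t,s)=-A^*D_tA\,U(t,s),\qquad U(s,s)=\mathrm{Id}.
\]
Each $U(t,s)$ is a contraction. The next bound holds for all families at once, so
$D_t$ may depend on $A$.

\begin{lemma}[Trace bound]\label{lem:trace}
Let $\alpha>1$ and $\eta>0$. W.h.p.\ the following holds for every set $S$ of
constraints, every family $(D_t)$, and all $s<t$. If $D$ is the identity on $S$
throughout a subinterval of $[s,t]$ of length $\ell$, then
\[
\frac1N|\tr U(t,s)|\le\Bigl(1-\frac{|S|}N\Bigr)_++\eta+\frac2{\sqrt\ell}.
\]
\end{lemma}
\begin{proof}
Let $A_S$ consist of the rows in $S$, put $K=A_S^TA_S/N$, and put
$b=(1-|S|/N)_++\eta$. We claim that w.h.p., for all $S$ and $\sigma\ge0$,
\begin{equation}\label{eq:count}
\#\{\text{eigenvalues of $K$ that are at most }\sigma^2\}\le(b+\sigma)N .
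\end{equation}
By monotonicity and eigenvalue interlacing, it suffices to treat $|S|=N$. The
mean singular value distribution of $A_S/\sqrt N$ then tends to the
quarter-circle law, whose density is at most $2/\pi$ \cite{mp}. The average of a
fixed Lipschitz function over these singular values is an $O(1/N)$-Lipschitz
function of the entries. By Gaussian concentration, a fixed deviation from its
mean has probability $e^{-\Omega(N^2)}$. A union bound over the at most $2^M$
sets $S$ and a finite grid of $\sigma\in[0,1]$ proves \eqref{eq:count}.

Start a propagator $U$ at a time in the subinterval, and put $\Sigma=UU^T$ and
$u=\tr\Sigma/N$. Then $0\preceq\Sigma\preceq\mathrm{Id}$. As long as we stay in
the subinterval, $A^*DA\succeq K$, and \eqref{eq:count} gives
\[
\dot u\le-\frac2N\tr(K\Sigma)\le-2\sigma^2(u-b-\sigma).
\]
When $u>b$, the choice $\sigma=(u-b)/2$ yields $\dot u\le-(u-b)^3/4$. After time
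$\ell/2$ we thus have $u\le b+2/\sqrt\ell$. Let $U_1,U_2$ be the propagators over
the two halves of the subinterval. The other factors of $U(t,s)$ are
contractions, so
$|\tr U(t,s)|\le\|U_1\|_F\|U_2\|_F\le N(b+2/\sqrt\ell)$.
\end{proof}

\subsection{The sum rule}
It is convenient to remove the projection from \eqref{eq:flow}. Put
$\rho_t=\exp(\int_0^t\mu)$ and $w_t=\rho_tx_t$. Then
\begin{equation}\label{eq:w}
\dot w=A^*(\kappa\|w\|-Aw)_+=\rho A^*f .
\end{equation}

\begin{proposition}\label{prop:sum}
There are absolute constants $c_1,t_0>0$ such that, for all $\alpha\in[1,2]$ and
all times $a\ge t_0$,
\[
\bigl(\kappa+p_a^{1/3}+\Gamma_a^{1/4}\bigr)P_a\ge c_1 .
\]
\end{proposition}
\begin{proof}
Put $\lambda=Lp_a^{1/3}+\Gamma_a^{1/4}$, where $L\ge1$ is an absolute constant
chosen at the end. The other constants in the proof do not depend on $L$. Since
$P_a\ge c$, the claim is immediate unless $\alpha\ge3/2$, $\lambda\le1$ and
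$\kappa P_a\le1$. We assume all three.

Place $\lceil1/\lambda\rceil$ consecutive windows of length $\ell=\lambda^{-2}$
after time $a$, and let $t$ be the end of the last one. Then
\[
t-a\le2\lambda^{-3},\qquad \int_a^tp\le2\lambda^{-3}p_a\le2L^{-3}.
\]
Since $-p^2\le\mu\le2\kappa p$, we get $\rho_s\asymp1$ on $[0,t]$ from
\eqref{eq:integrals}. On $[a,t]$ we have $\Gamma_s\le C\lambda^4$, and hence
$cp_a\le p_s\le p_a\le\lambda^3$.

\emph{Step 1: many constraints stay active.}
Let $b$ be the left endpoint of a window. By Proposition~\ref{prop:rigid}(b) and
Chebyshev's inequality,
\[
\alpha\Pr(f_b>\lambda p_b)\ge\alpha\Phi(\kappa-2\lambda)-C\lambda\ge z-C\lambda .
\]
Now let $N$ be finite, keeping $\lambda,p_a,p_b$ at their limiting values.
W.h.p., at each of these endpoints at least $(z-C\lambda)N$ forces exceed
$\lambda p_b$. The second identity in \eqref{eq:mono}, together with
\eqref{eq:integrals}, shows that w.h.p.
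\[
\int_a^t\|\dot f\|^2\le Cv_a^2\le C\lambda^4p_a^2 .
\]
So some window $W$, with left endpoint $b$, satisfies
$\int_W\|\dot f\|^2\le C\lambda^5p_a^2$. For this window,
\[
\frac1N\#\Bigl\{i:\int_W|\dot f_i|\ge\lambda p_b\Bigr\}
\le\frac{\ell\int_W\|\dot f\|^2}{\lambda^2p_b^2}\le C\lambda .
\]
Hence w.h.p.\ there is a set $S$ with $|S|\ge(z-C\lambda)N$ on which the forces
are strictly positive throughout the closed window $W$.

\emph{Step 2: integration by parts.}
Keep $N$ finite. In \eqref{eq:w}, replace the positive part by a smooth function
$\psi$ with $\psi=0$ on $(-\infty,0]$, $0\le\psi'\le1$, and $\psi'=1$ on
$[\epsilon,\infty)$. Let $\psi_s$ be the resulting vector of forces, and let
$D_s$ be the diagonal matrix of the values of $\psi'$. Let the $j$th column of
$G_s$ be the derivative of $w_s$ with respect to $A$, in the direction that adds
$\one$ to the $j$th column of $A$. Differentiating the equation gives $G_0=0$ and
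\[
\dot G=-A^*DA\,G+\ip\one{\psi_s}\,\mathrm{Id}
+(A^*D\one)\Bigl(\kappa\frac{w^TG}{\|w\|}-w^T\Bigr).
\]
By Gr\"onwall's inequality, $\|w_s\|$ and $\|G_s\|$ are at most
$\exp(C_t(1+\|A\|))$ on $[0,t]$. This bound has moments bounded uniformly in $N$
and $\epsilon$. The last term in the equation for $G$ has rank one. Gaussian
integration by parts and Duhamel's formula therefore give the sum rule
\begin{equation}\label{eq:sumrule}
\E\ip\one{Aw_t}=\frac1N\E\tr G_t
=\E\int_0^t\ip\one{\psi_s}\,\frac{\tr U(t,s)}N\,ds+O_t(1/N).
\end{equation}

\emph{Step 3: conclusion.}
Fix $A,x_0$ for which Step 1 and Lemma~\ref{lem:trace}, with $\eta=\lambda$, both
hold. For all small $\epsilon$, the matrix $D$ is the identity on $S$ throughout
$W$. Since $1-z\le2\kappa$, we get $|\tr U(t,s)|/N\le C(\kappa+\lambda)$ for
$s\le a$. For other $s$, and off this event, we use $|\tr U(t,s)|/N\le1$. Let
$\epsilon\to0$ and then $N\to\infty$ in \eqref{eq:sumrule}. The moment bounds
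justify both limits, and we obtain
\[
\rho_t\ip\one{\cA x_t}\le C(\kappa+\lambda)P_a+C\int_a^tp
\le C(\kappa+\lambda)P_a+CL^{-3}.
\]
On the other hand, $\ip\one{\cA x^\star}=\alpha\E\max(Z^\star,\kappa)\ge c$. By
Proposition~\ref{prop:upper}, the left side is at least $c$ once $t_0$ is large.
Choosing $L$ large completes the proof.
\end{proof}

\subsection{The accumulated force diverges}
Proposition~\ref{prop:sum} alone still allows exponential convergence. We exclude
it by showing that $x^\star$ is more sensitive to the matrix than an
exponentially convergent flow can be.

\begin{lemma}\label{lem:diverge}
For every $\alpha\in[1,2]$, we have $P_t\to\infty$.
\end{lemma}
\begin{proof}
For $\alpha<2$ this follows from Theorem~\ref{thm:crit}(b). Let $\alpha=2$, so
that $\kappa=0$, and suppose $P_\infty<\infty$. Since $p_t\to0$,
Proposition~\ref{prop:sum} shows that $\Gamma_t$ is eventually bounded away from
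zero. Then $p_t$ decays exponentially. By Proposition~\ref{prop:rigid}(a), so
does $\|x_t-x^\star\|$. Constants below may depend on $P_\infty$.

For small $\epsilon>0$ put $\varrho=\sqrt{1-\epsilon^2}$ and
$\cA_\epsilon=\varrho\cA+\epsilon\cA'$. Then
$\|\cA-\cA_\epsilon\|\le6\epsilon$, and $\cA_\epsilon=I_\epsilon+J_\epsilon^*$
with $I_\epsilon=\varrho I+\epsilon I'$ and $J_\epsilon=\varrho J+\epsilon J'$.
This pair has all the properties used in Section~\ref{sec:rigid}, so it has its
own solution $x^\star_\epsilon$. The matrix $\varrho A+\epsilon A'$ has the law of
$A$. Its limit flow $x^\epsilon_t$ therefore has the same $p_t$ and $\rho_t$, and
it converges exponentially to $x^\star_\epsilon$, uniformly in $\epsilon$.

\emph{The flow is stable.}
Here $c\le\rho_t\le1$. Put $\Delta=w-w^\epsilon$, $u=(\cA w)_-$ and
$u^\epsilon=(\cA_\epsilon w^\epsilon)_-$. The inequality
$(a_--b_-)(a-b)\le-(a_--b_-)^2$ gives
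\begin{align*}
\tfrac12\tfrac d{dt}\|\Delta\|^2
&=\ip{u-u^\epsilon}{\cA\Delta}+\ip{u^\epsilon}{(\cA-\cA_\epsilon)\Delta}\\
&\le-\|u-u^\epsilon\|^2+6\epsilon\|u-u^\epsilon\|+6\epsilon p\|\Delta\|
\le9\epsilon^2+6\epsilon p\|\Delta\| .
\end{align*}
Hence $\|x_t-x^\epsilon_t\|\le C\epsilon(\sqrt t+P_\infty)$. Taking
$t=C\log(1/\epsilon)$, we find
\begin{equation}\label{eq:stable}
\|x^\star-x^\star_\epsilon\|\le C\epsilon\sqrt{\log(1/\epsilon)} .
\end{equation}

\emph{The solution is not.}
Let $q=\ip{x^\star}{x^\star_\epsilon}$. The Gaussian variables $Z=Ix^\star$ and
$Y=I_\epsilon x^\star_\epsilon$ have correlation $\cos\theta=\varrho q$. Since
$x^\star=JZ_-$ and $x^\star_\epsilon=J_\epsilon Y_-$, identity \eqref{eq:kernel}
gives
\[
q=\varrho\ip{Z_-}{Y_-}=\varrho^2q+2\varrho\,\E Z_+Y_- .
\]
By Lemma~\ref{lem:cubic},
$\epsilon^2q\le C\theta^3\le C(\epsilon+\|x^\star-x^\star_\epsilon\|)^3$. This
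contradicts \eqref{eq:stable} as $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}(a)]
The upper bound is Proposition~\ref{prop:upper}. For times up to $t_0$, the lower
bound follows from $p_t\ge e^{-9t}$. Let $t_0\le a\le c\kappa^{-4}$, with no upper
restriction if $\kappa=0$. By \eqref{eq:integrals}, $\kappa P_a\le c_1/4$. By
Lemma~\ref{lem:diverge}, there is $b>a$ with $P_b=2P_a$.
Proposition~\ref{prop:sum} gives
\[
p_s^{1/3}+\Gamma_s^{1/4}\ge\frac{c_1}{4P_a}\qquad(a\le s\le b).
\]
If $p_a^{1/3}\ge c_1/(8P_a)$, then $p_a\ge cP_a^{-3}$. Otherwise, since $p$ is
decreasing, $\Gamma_s\ge cP_a^{-4}$ on $[a,b]$, and
\[
p_a\ge\int_a^b\Gamma_sp_s\,ds\ge cP_a^{-4}(P_b-P_a)=cP_a^{-3}.
\]
In both cases, $P_a\le Ca^{1/4}$ yields $p_a\ge ca^{-3/4}$.
\end{proof}

\section{Derivation of the relaxation time}\label{sec:relax}
From now on $N$ is finite and $\kappa=\kappa_c-\delta$. We need the following
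standard form of Kashin's inequality \cite{kashin}.

\begin{lemma}\label{lem:kashin}
W.h.p., every $\varphi\ge0$ in $\R^M$ satisfies
$\|\varphi\|\le C(\ip\one\varphi+\|A^*\varphi\|)$.
\end{lemma}
\begin{proof}
The smallest singular value of an $N\times k$ Gaussian matrix is below
$\sqrt N-\sqrt k-s$ with probability at most $e^{-s^2/2}$ \cite{davidson}. Take
$k=\lfloor cN\rfloor$ with $c$ small. By a union bound, w.h.p.\
$\|A^*\varphi_B\|\ge\|\varphi_B\|/2$ for all $\varphi$ and all sets $B$ of size
$k$. Let $B$ index the $k$ largest entries of $\varphi$. Then
$\|\varphi_{B^c}\|^2\le(N/k)\ip\one\varphi^2$ and
$\|\varphi_B\|\le2\|A^*\varphi\|+6\|\varphi_{B^c}\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
Let bars denote the flow with margin $\kappa_c$ and the same $A,x_0$. In either
regime, Theorem~\ref{thm:crit} and Proposition~\ref{prop:upper} show that on any
fixed bounded time interval, w.h.p.,
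\begin{equation}\label{eq:input}
\bar p_t\le C\min(1,t^{-1/\beta}),\qquad
\|\bar x_s-\bar x_t\|\le Ct^{1/2-1/\beta}\quad(s\ge t\ge1),
\end{equation}
and $\bar p_t\ge ct^{-1/\beta}$ for $1\le t\le\delta^{-\beta}$. In regime (a), the
last bound uses $\delta\ge C(2-\alpha)^3$. We work on this event for an interval
$[0,T]$, where $T\ge\delta^{-\beta}$ is so large that $\bar p_T\le\delta^2$. We
also assume $\|A\|\le3$ and the conclusion of Lemma~\ref{lem:kashin}. The rest of
the proof is deterministic, with $\delta$ small.

\emph{Step 1: the two flows stay close.}
Put $\Delta=x-\bar x$ and $\phi=f-\bar f$. Since both flows have unit norm,
\[
\tfrac d{dt}\|\Delta\|^2=2\ip\phi{A\Delta}-(\mu+\bar\mu)\|\Delta\|^2 .
\]
Monotonicity of the positive part gives
$\ip\phi{A\Delta}\le-\|\phi\|^2+2\delta\|\phi\|$. Since $\kappa\ge-\delta$, we have
$\mu\ge-2\delta p-p^2$, and hence
$-(\mu+\bar\mu)\le\delta^2+5\bar p^2+4\|\phi\|^2$. As long as
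$\|\Delta\|^2\le1/8$, it follows that
\[
\tfrac d{dt}\|\Delta\|^2\le-\tfrac12\|\phi\|^2+5\delta^2+5\bar p^2\|\Delta\|^2 .
\]
We have $\int_0^T\bar p^2\le C$, and $\delta^{2-\beta}$ is small. Gr\"onwall's
inequality therefore gives
\begin{equation}\label{eq:close}
\|\Delta_t\|^2+\int_0^t\|\phi\|^2\le C\delta^2t\qquad(t\le\delta^{-\beta}).
\end{equation}

\emph{Step 2: the power-law stage.}
Let $t_1=\eta\delta^{-\beta}$, where $\eta\le1/2$ is a small constant. For
$1\le t\le t_1$ we have $\delta^2\le\eta t^{-2/\beta}$. Since $p$ is decreasing,
\eqref{eq:close} gives
\[
tp_t^2\ge\frac12\int_t^{2t}\bar p^2-C\delta^2t,\qquad
\frac t2p_t^2\le2\int_{t/2}^t\bar p^2+C\delta^2t .
\]
Fixing $\eta$ small enough, we obtain
\begin{equation}\label{eq:early}
p_t\asymp t^{-1/\beta}\qquad(1\le t\le t_1).
\end{equation}
In particular, $p_{t_1/2}\asymp p_{t_1}\asymp\delta$.

\emph{Step 3: a lower bound on the rate.}
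Put $y=\bar x_T$, so that $\|(\kappa_c-Ay)_+\|\le\delta^2$. By \eqref{eq:input}
and \eqref{eq:close},
\[
\|x_{t_1}-y\|\le R:=C\delta^{1-\beta/2}.
\]
Consider the times $t\ge t_1$ until $\|x_t-y\|$ first reaches $2R$. At these times
$q=\ip xy\ge1/2$, and
\begin{equation}\label{eq:q}
\dot q=\ip f{Ay}-\mu q\ge(\kappa_c-\kappa q)\ip\one f-\delta^2p
\ge\frac\delta2\ip\one f-\delta^2p .
\end{equation}
Also $\dot q=\ip{\dot x}{y-x}\le2Rv$. We have
$\|A^*f\|\le v+|\kappa|\ip\one f+p^2$ and $p\le C\delta$, so
Lemma~\ref{lem:kashin} gives $p\le C(\ip\one f+v)$. Inserting this in
\eqref{eq:q} yields $(2R+\delta)v\ge c\delta p$. Thus
\begin{equation}\label{eq:rate}
\Gamma_t\ge c\delta^\beta,\qquad
\int_{t_1}^tp\le\frac{p_{t_1}}{c\delta^\beta}\le C\delta^{1-\beta}.
\end{equation}
By \eqref{eq:q}, the quantity $\|x-y\|^2=2-2q$ increases by at most
$2\delta^2\int p\le C\delta^{3-\beta}<R^2$. So $\|x_t-y\|$ never reaches $2R$, and
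\eqref{eq:rate} holds for all $t\ge t_1$.

\emph{Step 4: an upper bound on the rate.}
By \eqref{eq:early}, $\int_{t_1/2}^{t_1}\Gamma=\log(p_{t_1/2}/p_{t_1})\le C$. So
$\Gamma_s\le C\delta^\beta$ at some $s\in[t_1/2,t_1]$. After time $t_1/2$ we have
$\mu_-\le C\delta p$, and \eqref{eq:rate} gives
$\int_{t_1/2}^\infty\mu_-\le C\delta^{2-\beta}$. By Lemma~\ref{lem:mono}, the
function $\Gamma_t\exp(-2\int_s^t\mu_-)$ is nonincreasing. Hence
$\Gamma_t\le C\delta^\beta$ for all $t\ge t_1$, and $\Gamma_t$ has a limit
$\Gamma_\infty$.

We have shown that $\Gamma_t\asymp\delta^\beta$ on $[t_1,\infty)$. Integrating
$\dot p=-\Gamma p$ and using \eqref{eq:early} gives \eqref{eq:main}, after
adjusting the constants. It also gives
$\tau=1/(2\Gamma_\infty)\asymp\delta^{-\beta}$.
\end{proof}

Corollary~\ref{cor} follows by taking $\delta=\kappa_c\asymp2-\alpha$ in regime
(a) and inverting the two bounds in \eqref{eq:main}.

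\begin{thebibliography}{99}\small
\bibitem{agoritsas} E.~Agoritsas, G.~Biroli, P.~Urbani and F.~Zamponi.
Out-of-equilibrium dynamical mean-field equations for the perceptron model.
\emph{J. Phys. A} 51, 2018.
\bibitem{bayati} M.~Bayati and A.~Montanari. The dynamics of message passing on
dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inf.
Theory} 57, 2011.
\bibitem{bolthausen} E.~Bolthausen. An iterative construction of solutions of the
TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.}
325, 2014.
\bibitem{boydwong} D.~W. Boyd and J.~S.~W. Wong. On nonlinear contractions.
\emph{Proc. Amer. Math. Soc.} 20, 1969.
\bibitem{celentano} M.~Celentano, C.~Cheng and A.~Montanari. The high-dimensional
asymptotics of first order methods with random data. arXiv:2112.07572.
\bibitem{chatterjee} S.~Chatterjee. \emph{Superconcentration and Related Topics}.
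Springer, 2014.
\bibitem{cover} T.~M. Cover. Geometrical and statistical properties of systems of
linear inequalities with applications in pattern recognition. \emph{IEEE Trans.
Electron. Comput.} EC-14, 1965.
\bibitem{davidson} K.~R. Davidson and S.~J. Szarek. Local operator theory, random
matrices and Banach spaces. \emph{Handbook of the Geometry of Banach Spaces},
vol.~1, 2001.
\bibitem{folena} G.~Folena, A.~Manacorda and F.~Zamponi. Introduction to the
dynamics of disordered systems: equilibrium and gradient descent.
arXiv:2202.02413.
\bibitem{franz} S.~Franz, G.~Parisi, M.~Sevelev, P.~Urbani and F.~Zamponi.
Universality of the SAT-UNSAT (jamming) threshold in non-convex continuous
constraint satisfaction problems. \emph{SciPost Phys.} 2, 2017.
\bibitem{gamarnik} D.~Gamarnik and A.~Jagannath. The overlap gap property and
approximate message passing algorithms for $p$-spin models. \emph{Ann. Probab.}
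49, 2021.
\bibitem{gardner} E.~Gardner. The space of interactions in neural network models.
\emph{J. Phys. A} 21, 1988.
\bibitem{hwang} S.~Hwang and H.~Ikeda. Force balance controls the relaxation time
of the gradient descent algorithm in the satisfiable phase. \emph{Phys. Rev. E}
101, 2020. arXiv:1910.07307.
\bibitem{ikedanote} H.~Ikeda. Note: Relaxation time below jamming.
arXiv:2007.11166.
\bibitem{ikeda} H.~Ikeda. Universality of classical and quantum SAT-UNSAT
transitions of convex continuous satisfaction problems. arXiv:2208.08162.
\bibitem{kashin} B.~S. Kashin. Diameters of some finite-dimensional sets and
classes of smooth functions. \emph{Izv. Akad. Nauk SSSR} 41, 1977.
\bibitem{lerner} E.~Lerner, G.~D\"uring and M.~Wyart. A unified framework for
non-Brownian suspension flows and soft amorphous solids. \emph{Proc. Natl. Acad.
Sci. USA} 109, 2012.
\bibitem{manacorda} A.~Manacorda and F.~Zamponi. Gradient descent dynamics and the
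jamming transition in infinite dimensions. arXiv:2201.01161.
\bibitem{mp} V.~A. Mar\v cenko and L.~A. Pastur. Distribution of eigenvalues for
some sets of random matrices. \emph{Mat. Sb.} 72, 1967.
\bibitem{nash} J.~Nash. Continuity of solutions of parabolic and elliptic
equations. \emph{Amer. J. Math.} 80, 1958.
\bibitem{openai} OpenAI. Microscopic jamming in the negative spherical perceptron.
Preprint, github.com/openai/math, 2026.
\bibitem{paquette} C.~Paquette, B.~van Merri\"enboer, E.~Paquette and
F.~Pedregosa. Halting time is predictable for large models: a universality
property and average-case analysis. arXiv:2006.04299.
\bibitem{shcherbina} M.~Shcherbina and B.~Tirozzi. Rigorous solution of the
Gardner problem. \emph{Comm. Math. Phys.} 234, 2003.
\bibitem{stojnic} M.~Stojnic. Another look at the Gardner problem.
arXiv:1306.3979.
\end{thebibliography}
\end{document}
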